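\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,enumerate,mathrsfs,amsmath,amssymb}
\usepackage[pdfborder={0 0 0}]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\supp}{\operatorname{supp}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\prob}[1]{\mathscr P(#1)}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{{\rm id}}
\renewcommand{\d}{{\mathrm d}}

\begin{document}

\title{Uniqueness in $L^\infty$ optimal mass transportation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $L^\infty$ optimal transportation problem in $\R^d$ has exactly one restrictable solution, and that this solution is given by a map, whenever the first marginal gives no mass to Lipschitz hypersurfaces. The second marginal is arbitrary. This settles the uniqueness question left open by Champion, De Pascale and Juutinen, who treated finitely supported second marginals. The result holds for every strictly convex norm, and in this generality its assumptions are sharp.

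We reach the same conclusion for absolutely continuous first marginals in non-branching metric measure spaces with a measure contraction property, in particular in finite dimensional $\sf RCD$ spaces.

As a consequence, the optimal plans for the $L^p$ transportation distance converge as $p\to\infty$ without passing to a subsequence, and the limit is stable under weak convergence of the marginals.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\sfd)$ be a complete and separable metric space and let $\mu,\nu\in\prob X$ be Borel probability measures. We denote by $\Pi(\mu,\nu)$ the set of transport plans from $\mu$ to $\nu$. For $1\le p\le\infty$ the $L^p$ optimal transportation problem asks for the minimizers in
\[
 W_p(\mu,\nu)=\inf_{\lambda\in\Pi(\mu,\nu)}\|\sfd\|_{L^p(\lambda)}.
\]
For $1<p<\infty$ the basic result is due to Brenier \cite{B1991} and Gangbo and McCann \cite{GM1996}. If $X=\R^d$, $\mu$ is absolutely continuous and $W_p(\mu,\nu)<\infty$, then there is only one minimizer, and it is induced by a map: $\lambda=(\id,T)_\sharp\mu$.

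For $p=\infty$ the functional sees only the longest transport distance, and so it usually has many minimizers. Champion, De Pascale and Juutinen \cite{CDPJ2008} singled out among them the \emph{restrictable solutions}. These are the plans $\lambda$ such that every nonzero measure $\lambda'\le\lambda$ is, after normalization, optimal between its own marginals. For compactly supported measures in $\R^d$ they proved that such plans exist, and that they are exactly the \emph{infinitely cyclically monotone} plans. This means that
\begin{equation}\label{eq:ICM}
 \max_{1\le i\le k}\sfd(x_i,y_i)\le\max_{1\le i\le k}\sfd(x_{i+1},y_i)
\end{equation}
for all $k\ge1$ and $(x_1,y_1),\dots,(x_k,y_k)\in\supp\lambda$, with the convention $x_{k+1}=x_1$. We take \eqref{eq:ICM} as our definition and abbreviate it by ICM. When $\mu$ is absolutely continuous, it was also shown in \cite{CDPJ2008} that every ICM plan is induced by a map.

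Uniqueness was obtained in \cite[Theorem 5.4]{CDPJ2008} when $\nu$ is a finite sum of Dirac masses, and the general case was left open; see also the discussion by Garc\'ia Trillos and Slep\v cev in \cite[Section 1.3]{GTS2015}. The theory has since been extended to other costs by Jylh\"a \cite{J2015} and by Brizzi, De Pascale and Kausamo \cite{BDPK}. As far as we know, the available uniqueness statements in dimension larger than one still concern only the mass that is sent to atoms of $\nu$. The usual route to uniqueness is not available here. For $p<\infty$ the average of two optimal plans is optimal, and it can be induced by a map only if the two plans agree. For $p=\infty$ there is no evident reason for the average of two ICM plans to be ICM.
\medskip

Our first result answers the question. By a Lipschitz hypersurface we mean the graph of a Lipschitz function over a hyperplane of $\R^d$, which for $d=1$ is a point.

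\begin{theorem}\label{thm:main}
Let $\sfd$ be the distance given by a strictly convex norm on $\R^d$, and suppose that $\mu\in\prob{\R^d}$ gives zero mass to every Lipschitz hypersurface. Then for every $\nu\in\prob{\R^d}$ there is exactly one infinitely cyclically monotone plan in $\Pi(\mu,\nu)$. This plan is optimal for $W_\infty(\mu,\nu)$ and it is induced by a map.
\end{theorem}

As in McCann's theorem for the quadratic cost \cite{M1995}, no bounds on the supports or on the moments are needed. The assumptions are sharp in the following sense, see Proposition \ref{prop:sharp}. If the norm is not strictly convex, the conclusion fails for every $\mu$. If $\mu$ charges a Lipschitz hypersurface, it fails for some strictly convex norm, and in the plane it fails already for the Euclidean norm. For comparison, the quadratic cost only requires $\mu$ to vanish on graphs of differences of convex functions \cite{G2011}. We do not determine the exact class of measures for the Euclidean norm when $d\ge3$.

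The proof builds on the method with which Jylh\"a and Rajala \cite{JR2016} obtained their $L^\infty$ estimates. They remove a long jump from a plan by shifting mass along a chain of shorter steps. To bound the jumps of an optimal plan, they take an auxiliary chain that beats the jump with some room to spare. They move it onto the support of the plan, using the fact that balls have positive measure, and contradict cyclical monotonicity.

We apply this scheme to the longest jump in a stretch of one ICM plan, and let a second ICM plan provide the chain. The difficulty is that there is now no room to spare: the best steps available may be exactly as long as the jump. We therefore allow chains that only approximate their endpoint, and show in Lemma \ref{lma:chains} that these can cross such ties. At the end of a closed chain one tie remains. It is excluded in Lemma \ref{lma:noreturn} by combining the chains that start from several points.

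Some other ingredients have precedents as well. Breaking a tie by a small displacement of the starting point goes back to \cite{CDPJ2008}. Beiglb\"ock \cite{B2015} used the stationary process that follows two plans alternately to prove that cyclically monotone plans are optimal. Preorders defined by chains appear in the work of Bianchini and Caravenna \cite{BC2010}.
\medskip

The argument uses little of the linear structure, and it extends to metric spaces. A geodesic space is \emph{non-branching} if two constant speed geodesics on $[0,1]$ that agree on some interval $[0,t]$, $t>0$, are equal. For $A\subset X$, $y\in X$ and $0<t<1$ we write
\[
 A_{t,y}:=\{u\in X:\ \sfd(x,u)=t\,\sfd(x,y)\text{ and }\sfd(u,y)=(1-t)\,\sfd(x,y)\text{ for some }x\in A\}.
\]

\begin{theorem}\label{thm:metric}
Let $(X,\sfd)$ be a proper, geodesic and non-branching metric space with a locally finite Borel measure $\mm$. Suppose that for every compact $K\subset X$ there is a function $f\colon(0,1)\to[0,1]$ with $\limsup_{t\to0}f(t)>\frac12$ such that
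\begin{equation}\label{eq:contraction}
 \mm(A_{t,y})\ge f(t)\,\mm(A)\qquad\text{for all compact }A\subset K,\ y\in K\text{ and }0<t<1.
\end{equation}
Then for all $\mu,\nu\in\prob X$ with $\mu\ll\mm$ there is exactly one infinitely cyclically monotone plan in $\Pi(\mu,\nu)$. This plan is optimal for $W_\infty(\mu,\nu)$ and it is induced by a map.
\end{theorem}

Condition \eqref{eq:contraction} is the one under which Cavalletti and Huesmann \cite{CH2015} solved the problem for $1<p<\infty$. It follows from the measure contraction property ${\sf MCP}(K,N)$ of \cite{O2007}. Thus Theorem \ref{thm:metric} applies to the Heisenberg groups \cite{Ju2009}, and to ${\sf RCD}(K,N)$ spaces with $N<\infty$, which are non-branching by a theorem of Deng \cite{D2025}. In this generality we are not aware of an earlier proof even of the existence of an optimal map for $W_\infty$.
\medskip

Restrictable solutions were first found as subsequential limits of $L^p$ optimal plans. Uniqueness shows that no subsequence is needed. It also shows that the solution depends continuously on the marginals in the weak topology, although the value $W_\infty$ does not.

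\begin{theorem}\label{thm:convergence}
Let $(X,\sfd)$ and $\mu$ be as in Theorem \ref{thm:main} or in Theorem \ref{thm:metric}, let $\nu\in\prob X$, and let $(\id,T)_\sharp\mu$ be the ICM plan in $\Pi(\mu,\nu)$.
\begin{enumerate}
\item Suppose that $\mu_n\to\mu$ and $\nu_n\to\nu$ weakly, and that $p_n\in[1,\infty]$ tend to $\infty$. Let $\lambda_n\in\Pi(\mu_n,\nu_n)$ be optimal for $W_{p_n}$ with finite cost if $p_n<\infty$, and ICM if $p_n=\infty$. Then $\lambda_n\to(\id,T)_\sharp\mu$ weakly.
\item Suppose that $\mu$ and $\nu$ have compact supports, and let $\lambda_p$ be optimal for $W_p(\mu,\nu)$. Then, as $p\to\infty$,
\[
 \int\sfd^q(y,T(x))\,\d\lambda_p(x,y)\to0\quad\text{for all }1\le q<\infty,\qquad\text{and}\qquad\|\sfd\|_{L^\infty(\lambda_p)}\to W_\infty(\mu,\nu).
\]
\end{enumerate}
\end{theorem}

For example, match two empirical measures so that the longest edge is as short as possible, then the second longest, and so on. Such matchings are ICM, so by (1) they converge to $T$ as the samples from $\mu$ and $\nu$ grow. Likewise, under our assumptions any approximation scheme whose cluster points are ICM, such as the entropic scheme of \cite{BCDP2024}, converges.

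The paper has three further sections. In Section 2 we prove uniqueness for a general continuous cost under two conditions on $\mu$. In Section 3 we verify these conditions, which gives Theorems \ref{thm:main} and \ref{thm:metric}, and we discuss sharpness. Section 4 contains the proof of Theorem \ref{thm:convergence}.

\section{Comparison of monotone plans}

Throughout this section $X$ and $Y$ are Polish spaces, $c\colon X\times Y\to[0,\infty)$ is continuous and $\mu\in\prob X$. A set $\Gamma\subset X\times Y$ is ICM if \eqref{eq:ICM} holds in $\Gamma$ with $c$ in place of $\sfd$. A plan is ICM if its support is.

We call $(x_1,y_1),\dots,(x_k,y_k)$ a \emph{descending cycle} if
\[
 c(x_{i+1},y_i)<c(x_i,y_i)\qquad\text{for all }i,\text{ where }x_{k+1}=x_1.
\]
An ICM set contains no descending cycles. Our goal is the following result.

\begin{theorem}\label{thm:abstract}
Suppose that every compact set $E\subset X$ with $\mu(E)>0$ has the following two properties.
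\begin{enumerate}[\rm(A)]
\item If $S\colon E\to Y$ is continuous and $c(x,S(x))>0$ on $E$, then there are $x,x'\in E$ with $c(x',S(x))<c(x,S(x))$.
\item If $S_1,S_2\colon E\to Y$ are continuous, and $S_1(x)\ne S_2(x)$ and $c(x,S_1(x))=c(x,S_2(x))$ on $E$, then the union of the graphs of $S_1$ and $S_2$ contains a descending cycle.
\end{enumerate}
Then for every $\nu\in\prob Y$ there is exactly one ICM plan in $\Pi(\mu,\nu)$. It minimizes $\|c\|_{L^\infty(\lambda)}$ over $\Pi(\mu,\nu)$ and it is induced by a Borel map.
\end{theorem}

We will apply (A) and (B) to Borel maps on Borel sets of positive measure. This is possible because, by Lusin's theorem, such a set contains a compact set of positive measure on which the maps are continuous.

\subsection{Existence of the transport map}

The first lemma is known \cite{CDPJ2008,J2015}, and we include its short proof. Recall that $\Gamma$ is $c$-cyclically monotone if \eqref{eq:ICM} holds in $\Gamma$ for $c$ with sums in place of maxima. For a continuous nonnegative cost optimal plans exist, and an optimal plan with finite cost has cyclically monotone support \cite[Theorems 4.1 and 5.10]{V2009}.

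\begin{lemma}\label{lma:limit}
Suppose that $\lambda_n\to\lambda$ weakly in $\prob{X\times Y}$ and that $p_n\in[1,\infty]$ tend to $\infty$. If $\supp\lambda_n$ is $c^{p_n}$-cyclically monotone, or ICM when $p_n=\infty$, then $\lambda$ is ICM. Moreover, every $\Pi(\mu,\nu)$ contains an ICM plan that minimizes $\|c\|_{L^\infty(\lambda)}$.
\end{lemma}

\begin{proof}
Any $k$ points of $\supp\lambda_n$ satisfy
\[
 \max_ic(x_i,y_i)\le k^{1/p_n}\max_ic(x_{i+1},y_i).
\]
Every point of $\supp\lambda$ is a limit of points of $\supp\lambda_n$, so the first claim follows.

For the second claim we may replace $c$ by $c/(1+c)$, and so assume that $c$ is bounded. Let $\lambda_n\in\Pi(\mu,\nu)$ be optimal for the cost $c^n$. A subsequence converges to an ICM plan $\lambda$. Along it, for every $q<\infty$ and $\bar\lambda\in\Pi(\mu,\nu)$,
\[
 \|c\|_{L^q(\lambda)}=\lim_n\|c\|_{L^q(\lambda_n)}\le\liminf_n\|c\|_{L^n(\lambda_n)}\le\|c\|_{L^\infty(\bar\lambda)}.
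\]
It remains to let $q\to\infty$.
\end{proof}

In the rest of this section we assume (A) and (B).

\begin{lemma}\label{lma:graph}
Every ICM plan with first marginal $\mu$ is induced by a Borel map.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the support of the plan. By disintegration, it is enough to show that for $\mu$-almost every $x$ there is at most one $y$ with $(x,y)\in\Gamma$. Suppose this fails. The Jankov--von Neumann selection theorem \cite[Theorem 18.1]{K1995} and Lusin's theorem then give a compact set $E$ with $\mu(E)>0$ and continuous maps $S_1,S_2\colon E\to Y$ whose graphs are disjoint and contained in $\Gamma$.

By (B), the set where $c(x,S_1(x))=c(x,S_2(x))$ is $\mu$-null. Hence, after possibly exchanging the maps, $c(x,S_2(x))<c(x,S_1(x))$ at some point of $\supp(\mu|_E)$. Shrinking $E$ around this point, we may assume that
\[
 c(x,S_2(x'))<c(x,S_1(x))\qquad\text{for all }x,x'\in E.
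\]
By (A) there are $x,x'\in E$ for which also $c(x',S_1(x))<c(x,S_1(x))$. The two points $(x,S_1(x))$ and $(x',S_2(x'))$ of $\Gamma$ now violate \eqref{eq:ICM}.
\end{proof}

\subsection{Chains of short steps}

Fix an ICM plan $(\id,T)_\sharp\mu$ and denote its support by $\Gamma$.

\begin{definition}
Let $t\ge0$. A \emph{$t$-chain} from $y\in Y$ is a finite sequence $y=w_0,w_1,\dots,w_k$, with $k\ge0$, for which there are $z_1,\dots,z_k\in X$ such that
\[
 (z_i,w_i)\in\Gamma\quad\text{and}\quad c(z_i,w_{i-1})<t\qquad\text{for }i=1,\dots,k.
\]
We write $y\preceq_ty'$ if every neighbourhood of $y'$ contains the endpoint of a $t$-chain from $y$.
\end{definition}

A $t$-chain describes a rerouting in which the mass at $z_i$ is sent to $w_{i-1}$ instead of $w_i$, at a cost below $t$. The next lemma is the key to the proof. Its last part says that steps of cost exactly $t$ may almost always be used as well.

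\begin{lemma}\label{lma:chains}
The relations $\preceq_t$ have the following properties.
\begin{enumerate}
\item The relation $\preceq_t$ is reflexive and transitive, and it increases with $t$. The sets $\{y':y\preceq_ty'\}$ are closed, and $\{(y,y',t):y\preceq_ty'\}$ is a Borel set.
\item If $(x,y)\in\Gamma$, $t=c(x,y)$ and $y\preceq_ty'$, then $c(x,y')\ge t$.
\item If $S\colon X\to Y$ is a Borel map, then for $\mu$-almost every $x$ we have
\[
 S(x)\preceq_tT(x)\qquad\text{for all }t>0\text{ with }t\ge c(x,S(x)).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Reflexivity, monotonicity in $t$ and closedness are immediate. Suppose that $y\preceq_ty'$, and take a $t$-chain from $y'$ with $k\ge1$. The condition $c(z_1,y')<t$ remains true if $y'$ is moved slightly. Thus $w_1,\dots,w_k$ can be appended to a $t$-chain from $y$ that ends close enough to $y'$. Consequently $y\preceq_tw$ for every endpoint $w$ of a $t$-chain from $y'$, and transitivity follows by closedness.

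Let $\mathcal U$ be a countable base of $Y$. For $U\in\mathcal U$, the set $O_U$ of pairs $(y,t)$ such that some $t$-chain from $y$ ends in $U$ is open. We have $y\preceq_ty'$ if and only if $(y,t)\in O_U$ for all $U\in\mathcal U$ containing $y'$. This is a Borel condition.

(2) If $c(x,y')<t$, then some $t$-chain $y=w_0,\dots,w_k$ satisfies $c(x,w_k)<t$. Consider the points $(x,w_0),(z_1,w_1),\dots,(z_k,w_k)$ of $\Gamma$. For them the left-hand side of \eqref{eq:ICM} is at least $t$ and the right-hand side is less than $t$, which is impossible.

(3) For $U\in\mathcal U$ define
\begin{align*}
 G_U&:=\{z\in X:\ (z,T(z))\in\Gamma\text{ and }T(z)\in U\},\\
 N_U&:=\{x\in G_U:\ 0<c(x,S(x))\le c(z,S(x))\text{ for all }z\in G_U\}.
\end{align*}
The set $N_U$ is Borel, because $\{(y,s):s\le c(z,y)\text{ for all }z\in G_U\}$ is closed. By (A) it is $\mu$-null.

Take $x$ outside all the sets $N_U$ with $(x,T(x))\in\Gamma$, and let $t>0$ satisfy $t\ge c(x,S(x))$. If $T(x)\in U\in\mathcal U$, then $x\in G_U\setminus N_U$. Hence there is $z\in G_U$ with $c(z,S(x))<t$; when $c(x,S(x))=0$ we can take $z=x$. Then $S(x),T(z)$ is a $t$-chain that ends in $U$.
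\end{proof}

By part (2), chains cannot lead from $T(x)$ to a target that is strictly better for $x$. We now show that for almost every $x$ they cannot lead to another equally good target either.

\begin{lemma}\label{lma:noreturn}
If $S\colon X\to Y$ is a Borel map, then the set
\[
 F:=\big\{x\in X:\ S(x)\ne T(x),\ \ c(x,S(x))\le c(x,T(x))\ \text{ and }\ T(x)\preceq_{c(x,T(x))}S(x)\big\}
\]
is $\mu$-null.
\end{lemma}

\begin{proof}
The set $F$ is Borel by Lemma \ref{lma:chains}(1). Discarding a null set, we may assume that $(x,T(x))\in\Gamma$ for all $x\in F$. Then $c(x,S(x))=c(x,T(x))$ on $F$ by Lemma \ref{lma:chains}(2).

If $\mu(F)>0$, then (B) gives a descending cycle $(x_i,y_i)_{i=1}^k$ with $x_i\in F$ and $y_i\in\{S(x_i),T(x_i)\}$. Number it so that $t:=c(x_1,T(x_1))$ is the largest of the values $c(x_i,y_i)=c(x_i,T(x_i))$. Since $x_i\in F$, we have $T(x_i)\preceq_ty_i$. Since $c(x_{i+1},y_i)<t$, we also have $y_i\preceq_tT(x_{i+1})$. Therefore
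\[
 T(x_1)\preceq_ty_1\preceq_tT(x_2)\preceq_t\dots\preceq_tT(x_k)\preceq_ty_k.
\]
But $c(x_1,y_k)<t$, which contradicts Lemma \ref{lma:chains}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abstract}]
By Lemmas \ref{lma:limit} and \ref{lma:graph} only uniqueness is left to prove. Let $(\id,T_1)_\sharp\mu$ and $(\id,T_2)_\sharp\mu$ be ICM plans in $\Pi(\mu,\nu)$, with supports $\Gamma_1,\Gamma_2$ and relations $\preceq^1_t,\preceq^2_t$. Suppose that $\{T_1\ne T_2\}$ has positive measure, and let $\mu'$ be the normalized restriction of $\mu$ to this set. The maps agree on the complement, so
\[
 (T_1)_\sharp\mu'=(T_2)_\sharp\mu'=:\nu'.
\]
Let $\mu'=\int\mu'_y\,\d\nu'(y)$ be the disintegration of $\mu'$ with respect to $T_2$. The Markov kernel $x\mapsto\mu'_{T_1(x)}$ preserves $\mu'$. It thus defines a stationary process $(x_n)_{n\in\Z}$ in which every $x_n$ has law $\mu'$ and, almost surely,
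\[
 y_n:=T_1(x_n)=T_2(x_{n+1})\qquad\text{for all }n.
\]
Set
\[
 m_n:=\max\{c(x_n,y_n),\,c(x_n,y_{n-1})\}.
\]
Since $\mu'\ll\mu$, the following statements hold almost surely for every $n\in\Z$.
\begin{enumerate}[(a)]
\item We have $(x_n,y_n)\in\Gamma_1$, $(x_n,y_{n-1})\in\Gamma_2$, $y_n\ne y_{n-1}$ and $m_n>0$. The last claim follows from (B), as pairs of zero cost cannot form a descending cycle.
\item If $t\ge m_n$, then $y_{n-1}\preceq^1_ty_n$ and $y_n\preceq^2_ty_{n-1}$. This is Lemma \ref{lma:chains}(3), applied with $(T,S)=(T_1,T_2)$ and with $(T,S)=(T_2,T_1)$.
\item At least one of the relations $y_n\preceq^1_{m_n}y_{n-1}$ and $y_{n-1}\preceq^2_{m_n}y_n$ fails. Indeed, by Lemma \ref{lma:noreturn} the first one fails if $m_n=c(x_n,y_n)$, and the second one fails if $m_n=c(x_n,y_{n-1})$.
\item The triple $(x_n,y_{n-1},y_n)$ is a cluster point of $(x_j,y_{j-1},y_j)$ both as $j\to+\infty$ and as $j\to-\infty$. This is the Poincar\'e recurrence theorem, applied to a countable base of $X\times Y\times Y$.
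\end{enumerate}
We fix one realization with these properties and show that it cannot exist.
\medskip

Suppose first that $m_n\le m_0=:t$ for all $n\in\Z$. By (b), $y_0\preceq^1_ty_n$ for all $n\ge0$. By (d), $y_{-1}$ is a cluster point of these $y_n$, and so $y_0\preceq^1_ty_{-1}$. In the same way $y_{-1}\preceq^2_ty_n$ for all $n\le-1$, and so $y_{-1}\preceq^2_ty_0$. This contradicts (c) for $n=0$.
\medskip

Suppose then that $m_k>m_0$ for some $k$. By (d) and the continuity of $c$ we may take $k>0$. Note that $c(x_0,y_{-1})\le m_0<m_k$. Using (d) again, choose $n\ge k$ with $(x_{n+1},y_n)$ so close to $(x_0,y_{-1})$ that
\begin{equation}\label{eq:closing}
 c(x_0,y_n)<m_k\qquad\text{and}\qquad c(x_{n+1},y_{-1})<m_k.
\end{equation}
Let $t=m_i$ be the largest of $m_0,\dots,m_n$. Then $t\ge m_k$ and $1\le i\le n$. Since $(x_0,y_0)\in\Gamma_1$ and $(x_{n+1},y_n)\in\Gamma_2$, the inequalities \eqref{eq:closing} give $y_n\preceq^1_ty_0$ and $y_{-1}\preceq^2_ty_n$. Together with (b) we obtain two closed loops,
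\[
 y_0\preceq^1_ty_1\preceq^1_t\dots\preceq^1_ty_n\preceq^1_ty_0
 \qquad\text{and}\qquad
 y_n\preceq^2_ty_{n-1}\preceq^2_t\dots\preceq^2_ty_{-1}\preceq^2_ty_n.
\]
Both contain $y_{i-1}$ and $y_i$. By transitivity $y_i\preceq^1_ty_{i-1}$ and $y_{i-1}\preceq^2_ty_i$, which contradicts (c) for the index $i$.

We conclude that $T_1=T_2$ $\mu$-almost everywhere.
\end{proof}

\section{Uniqueness in normed and metric spaces}

In this section we prove Theorems \ref{thm:main} and \ref{thm:metric} by checking conditions (A) and (B).

\subsection{Measures vanishing on Lipschitz hypersurfaces}

It takes no extra work to treat a general continuous cost $c\colon\R^d\times Y\to[0,\infty)$. We denote the Euclidean norm by $|\cdot|$. Let $K(x,y)$ be the set of those $v\in\R^d$ for which there is $\eps>0$ such that
\begin{equation}\label{eq:cone}
 c(x+\tau w,y)<c(x,y)\qquad\text{whenever }0<\tau<\eps\text{ and }|w-v|<\eps.
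\end{equation}
This is an open cone that does not contain the origin.

\begin{proposition}\label{prop:cones}
Suppose that
\begin{enumerate}
\item $K(x,y)\ne\emptyset$ whenever $c(x,y)>0$, and
\item $K(x,y)\cap(-K(x,y'))\ne\emptyset$ whenever $y\ne y'$ and $c(x,y)=c(x,y')$.
\end{enumerate}
If $\mu\in\prob{\R^d}$ gives zero mass to every Lipschitz hypersurface, then {\rm(A)} and {\rm(B)} hold.
\end{proposition}

\begin{proof}
We begin with a standard observation. Let $0<\eps\le|v|$, and suppose that a set $H\subset\R^d$ contains no pair of points
\begin{equation}\label{eq:pair}
 x,\quad x'=x+\tau w\qquad\text{with }0<\tau<\eps\text{ and }|w-v|<\eps.
\end{equation}
Cut $H$ into countably many pieces of diameter less than $\eps^2/2$. No difference of two points of the same piece lies in the cone $\{\tau w:\tau>0,\ |w-v|<\eps/2\}$. Each piece is therefore contained in a Lipschitz graph over $v^\perp$, and $H$ is $\mu$-null.

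Let $E$ and $S$ be as in (A). For $v\in\mathbb Q^d$ and rational $0<\eps\le|v|$, let $H_{v,\eps}$ be the set of those $x\in E$ for which \eqref{eq:cone} holds with $y=S(x)$. By (1) these countably many sets cover $E$. One of them is not $\mu$-null, and so it contains a pair \eqref{eq:pair}. This pair satisfies $c(x',S(x))<c(x,S(x))$.

Now let $E$, $S_1$ and $S_2$ be as in (B). This time let $H_{v,\eps}$ consist of those $x\in E$ for which \eqref{eq:cone} holds both for $(v,S_1(x))$ and for $(-v,S_2(x))$. By (2) these sets cover $E$, and again one of them contains a pair \eqref{eq:pair}. Since $x'=x+\tau w$ and $x=x'-\tau w$, we have
\[
 c(x',S_1(x))<c(x,S_1(x))\qquad\text{and}\qquad c(x,S_2(x'))<c(x',S_2(x')).
\]
Thus $(x,S_1(x)),(x',S_2(x'))$ is a descending cycle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $c(x,y)=\|y-x\|$. Open balls are convex, so $v\in K(x,y)$ as soon as $\|y-(x+\tau v)\|<\|y-x\|$ for one $\tau>0$. In particular $y-x\in K(x,y)$ when $y\ne x$.

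Suppose that $y\ne y'$ and $\|y-x\|=\|y'-x\|=r$, and put $v=y-y'$. By strict convexity,
\[
 \|y-(x+\tfrac12v)\|=\|y'-(x-\tfrac12v)\|=\|\tfrac12(y-x)+\tfrac12(y'-x)\|<r.
\]
Hence $v\in K(x,y)\cap(-K(x,y'))$. The claim follows from Proposition \ref{prop:cones} and Theorem \ref{thm:abstract}.
\end{proof}

Proposition \ref{prop:cones} also covers costs that are differentiable in $x$ where they are positive. In that case it is enough that $\nabla_xc(x,y)\ne0$ when $c(x,y)>0$, and that distinct points $y,y'$ with $c(x,y)=c(x,y')$ have positive cost and give gradients with different directions.

Since (A) and (B) can be checked on small sets, the proof can also be carried out in charts. On a complete Riemannian manifold, $K(x,y)$ contains the half-space $\{v:\langle v,e\rangle>0\}$, where $e$ is the initial direction of any minimizing geodesic from $x$ to $y$. Distinct points at the same distance from $x$ have distinct directions $e,e'$, and $v=e-e'$ verifies (2). So Theorem \ref{thm:main} holds on such manifolds too, for measures that vanish on Lipschitz hypersurfaces in charts.

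Next we show that the assumptions of Theorem \ref{thm:main} are needed.

\begin{proposition}\label{prop:sharp}
Let $\mu\in\prob{\R^d}$. In each of the following cases there is an ICM plan with first marginal $\mu$ that is not induced by a map.
\begin{enumerate}
\item The norm is not strictly convex.
\item The measure $\mu$ charges a Lipschitz hypersurface $\Sigma$, and the norm is a suitable strictly convex norm depending on $\Sigma$.
\item The measure $\mu$ charges a Lipschitz hypersurface $\Sigma$, $d=2$, and the norm is Euclidean.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $\|y-x\|=1$ for all $(x,y)\in\Gamma$, and that there is $\phi\colon\R^d\to\R$ with
\begin{equation}\label{eq:order}
 \phi(x')>\phi(x)\qquad\text{whenever }(x,y)\in\Gamma\text{ and }\|y-x'\|<1.
\end{equation}
Then $\Gamma$ is ICM, because $\phi$ would increase strictly all the way around a cycle violating \eqref{eq:ICM}. In each case we find such a closed set $\Gamma$ whose section over every $x$ has one or two points, and has two points on a set of positive measure. Dividing the mass at $x$ equally among these points gives the plan.

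(1) There are unit vectors $v_1\ne v_2$ and a linear functional $\phi$ of norm one with $\phi(v_1)=\phi(v_2)=1$. Take $\Gamma=\{(x,x+v_j):x\in\R^d,\ j=1,2\}$. In the situation of \eqref{eq:order} we have $\phi(x')>\phi(y)-1=\phi(x)$.

(2) Write $x=(\bar x,x_d)$ in orthonormal coordinates in which $\Sigma=\{x_d=h(\bar x)\}$, where $h$ is $L$-Lipschitz. The norm
\[
 \|x\|:=\tfrac12(|x|+|x_d|)+L|\bar x|
\]
is strictly convex, $\|e_d\|=1$, and $g(x):=x_d-h(\bar x)$ is $1$-Lipschitz with respect to it. Take
\[
 \Gamma=\{(x,x+e_d):g(x)\ge0\}\cup\{(x,x-e_d):g(x)\le0\}\qquad\text{and}\qquad\phi=|g|.
\]
Again $\phi(x')>\phi(y)-1=\phi(x)$. The sections over $\Sigma$ have two points.

(3) Parametrize $\Sigma$ as $\sigma(s)=(s,h(s))$, where $h$ is $L$-Lipschitz. Let $e_\pm=(\cos\theta,\pm\sin\theta)$, with $\theta>0$ so small that $L\sin\theta<\cos\theta$. The functions $s\mapsto\sigma(s)\cdot e_\pm$ are increasing homeomorphisms of $\R$. Let $\phi_\pm(x)$ be the value of $s$ for which $\sigma(s)\cdot e_\pm=x\cdot e_\pm$, and take
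\[
 \phi=\max\{\phi_+,\phi_-\},\qquad\Gamma=\{(x,x+e_+):\phi_+(x)=\phi(x)\}\cup\{(x,x+e_-):\phi_-(x)=\phi(x)\}.
\]
If $(x,x+e_\pm)\in\Gamma$ and $|x+e_\pm-x'|<1$, then $x'\cdot e_\pm>x\cdot e_\pm$. Thus $\phi(x')\ge\phi_\pm(x')>\phi_\pm(x)=\phi(x)$. On $\Sigma$ we have $\phi_+=\phi_-$, so the sections there have two points.
\end{proof}

Uniqueness itself can also fail when either assumption is dropped.

\begin{example}
In the Euclidean plane, let $\mu$ be uniform on $\{0\}\times[0,1]$ and let $\nu=\frac12(\delta_{(1,0)}+\delta_{(-1,0)})$. On $\supp\mu\times\supp\nu$ the distance depends only on the first variable, so every plan is ICM.

For the maximum norm, let $\mu$ and $\nu$ be uniform on $[0,1]^2$ and $[1,2]\times[0,1]$. If $\psi\colon[0,1]\to[0,1]$ preserves the Lebesgue measure, then the map $(x_1,x_2)\mapsto(x_1+1,\psi(x_2))$ induces an ICM plan, by \eqref{eq:order} with $\phi(x)=x_1$. This space satisfies \eqref{eq:contraction}, so non-branching cannot be removed from Theorem \ref{thm:metric}.
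\end{example}

\subsection{Non-branching metric measure spaces}

Let $(X,\sfd,\mm)$ be as in Theorem \ref{thm:metric} and let $c=\sfd$. We say that $u$ is \emph{between} $a$ and $b$ if $\sfd(a,u)+\sfd(u,b)=\sfd(a,b)$. We use non-branching in the form
\begin{equation}\label{eq:NB}
 \begin{gathered}
 \text{if $u\ne a$ is between $a$ and $b$ and also between $a$ and $b'$,}\\
 \text{and if $\sfd(u,b)=\sfd(u,b')$, then $b=b'$.}
 \end{gathered}
\end{equation}
To see this, continue one geodesic from $a$ to $u$ first to $b$ and then to $b'$.

Following Gigli \cite{G2012} and Cavalletti and Huesmann \cite{CH2015}, we will move a set slightly in two ways and show that the images must overlap. For this we need to extend \eqref{eq:contraction} to targets that vary with the point. No Kantorovich potential is available for choosing the approximating targets, and we use an ordering in its place.

\begin{lemma}\label{lma:contraction}
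Let $E\subset X$ be compact and let $S\colon E\to X$ be a continuous map whose graph contains no descending cycle. Suppose that $0<\tau<\min_{x\in E}\sfd(x,S(x))$, and let $f$ be the function in \eqref{eq:contraction} for the closed $\tau$-neighbourhood of $E$. Then for every $0<t<1$ the compact set
\[
 E_t(S):=\{u\in X:\ \text{for some $x\in E$, $\ \sfd(x,u)=t\tau$ and $u$ is between $x$ and $S(x)$}\}
\]
satisfies $\mm(E_t(S))\ge f(t)\,\mm(E)$.
\end{lemma}

\begin{proof}
Given $\delta>0$, take $x_1,\dots,x_n\in E$ such that the open balls $B(x_k,\delta)$ cover $E$. Since there are no descending cycles, we can number these points so that
\begin{equation}\label{eq:sorted}
 \sfd(x_j,S(x_k))<\sfd(x_k,S(x_k))\quad\text{implies}\quad k<j.
\end{equation}
Choose $z_k$ between $x_k$ and $S(x_k)$ with $\sfd(x_k,z_k)=\tau$. Let $A^k$ be the set of those $x\in E$ for which $k$ is the largest index with $\sfd(x,z_k)<\tau+\delta$. The sets $A^k$ form a Borel partition of $E$.

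The sets $A^k_{t,z_k}$ are pairwise disjoint. Indeed, suppose that $k<l$ and that a common point of $A^k_{t,z_k}$ and $A^l_{t,z_l}$ comes from $x\in A^k$ and $x'\in A^l$. Then
\[
 \sfd(x,z_l)\le t\,\sfd(x,z_k)+(1-t)\,\sfd(x',z_l)<\tau+\delta,
\]
contrary to the maximality of $k$.

Let $V\supset E_t(S)$ be open. We claim that all the sets $A^k_{t,z_k}$ lie in $V$ when $\delta$ is small. Otherwise, along a sequence $\delta\to0$, we find an index $k=k(\delta)$, a point $x^\delta\in A^k$ and a point $u^\delta\in\{x^\delta\}_{t,z_k}\setminus V$. By properness we may assume that
\[
 x^\delta\to x,\qquad x_k\to x^*,\qquad z_k\to z,\qquad u^\delta\to u\notin V.
\]
Choose $j=j(\delta)$ with $\sfd(x^\delta,x_j)<\delta$. Then $\sfd(x^\delta,z_j)<\tau+\delta$, and so $j\le k$. By \eqref{eq:sorted} we get $\sfd(x_j,S(x_k))\ge\sfd(x_k,S(x_k))$. Passing to the limit and using $\sfd(x,z)\le\tau$, we obtain
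\[
 \sfd(x,S(x^*))\ge\sfd(x^*,S(x^*))=\tau+\sfd(z,S(x^*))\ge\sfd(x,z)+\sfd(z,S(x^*)).
\]
By the triangle inequality, equality holds throughout. Thus $\sfd(x,z)=\tau=\sfd(x^*,z)$, and $z\ne S(x^*)$ is between $S(x^*)$ and each of $x$ and $x^*$. Now \eqref{eq:NB} gives $x=x^*$. Therefore $z$ is between $x$ and $S(x)$, and $u\in\{x\}_{t,z}\subset E_t(S)\subset V$. This contradiction proves the claim.

Applying \eqref{eq:contraction} to compact subsets of the sets $A^k$ and summing over $k$, we get $\mm(V)\ge f(t)\,\mm(E)$. The lemma follows by taking the infimum over $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:metric}]
Let $E$ be compact with $\mu(E)>0$, so that $\mm(E)>0$. Denote by $E^r$ the closed $r$-neighbourhood of $E$, and note that $\mm(E^r)\to\mm(E)$ as $r\to0$.

Suppose that (A) fails for a map $S$. Then the graph of $S$ contains no descending cycle, and $E_t(S)$ is disjoint from $E$. Both sets lie in $E^{t\tau}$, and so Lemma \ref{lma:contraction} gives $(1+f(t))\,\mm(E)\le\mm(E^{t\tau})$. This is impossible as $t\to0$.

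Suppose that (B) fails for $S_1$ and $S_2$. The common value $\sfd(x,S_1(x))=\sfd(x,S_2(x))$ is positive, since $S_1(x)\ne S_2(x)$. Thus Lemma \ref{lma:contraction} applies to both maps with the same $\tau$ and $f$. We claim that $E_t(S_1)$ and $E_t(S_2)$ are disjoint.

Assume instead that $\sfd(x,u)=\sfd(x',u)=t\tau$, where $u$ is between $x$ and $S_1(x)$ and also between $x'$ and $S_2(x')$. If $x=x'$, then \eqref{eq:NB} with $a=x$ gives $S_1(x)=S_2(x)$, which is false. If $x\ne x'$, then \eqref{eq:NB} with $a=S_1(x)$ shows that $u$ is not between $S_1(x)$ and $x'$. Hence
\[
 \sfd(x',S_1(x))<t\tau+\sfd(u,S_1(x))=\sfd(x,S_1(x)),
\]
and symmetrically $\sfd(x,S_2(x'))<\sfd(x',S_2(x'))$. This is a descending cycle, which we assumed not to exist.

It follows that $2f(t)\,\mm(E)\le\mm(E^{t\tau})$ for all $t$, contradicting $\limsup_{t\to0}f(t)>\frac12$. So (A) and (B) hold, and Theorem \ref{thm:abstract} applies.
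\end{proof}

\section{Convergence of optimal transport plans}

It remains to prove Theorem \ref{thm:convergence}. Weak convergence does not control the longest transport distance. For that we use one more chain, this time through the sets of a finite partition, as in \cite[Lemma 2.2]{JR2016}.

\begin{lemma}\label{lma:longest}
Suppose that $\supp\nu$ is the disjoint union of Borel sets $U_1,\dots,U_N$ of diameter at most $\eps$. If $1\le p<\infty$ and $\lambda\in\Pi(\mu,\nu)$ has $\sfd^p$-cyclically monotone support, then
\[
 \|\sfd\|_{L^\infty(\lambda)}\le N^{1/p}\big(W_\infty(\mu,\nu)+\eps\big).
\]
\end{lemma}

\begin{proof}
Take $\bar\lambda\in\Pi(\mu,\nu)$ with $W:=\|\sfd\|_{L^\infty(\bar\lambda)}<\infty$. Glue $\lambda$ and $\bar\lambda$ along their first marginal to a measure on triples $(x,y,\bar y)$. Almost every triple satisfies $(x,y)\in\supp\lambda$ and $\sfd(x,\bar y)\le W$, and we consider only such triples.

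Let $a_{ij}$ be the measure of $\{\bar y\in U_i,\ y\in U_j\}$. We have $\sum_ja_{ij}=\nu(U_i)=\sum_ja_{ji}$ for every $i$. Therefore, in the directed graph formed by the pairs $(i,j)$ with $a_{ij}>0$, every edge lies on a cycle of length $k\le N$. Consequently almost every triple $(x_1,y_1,\bar y_1)$ can be completed to a cycle of triples $(x_l,y_l,\bar y_l)_{l=1}^k$ in which $y_l$ and $\bar y_{l+1}$ belong to the same set of the partition. Then $\sfd(x_{l+1},y_l)\le W+\eps$, and cyclical monotonicity gives
\[
 \sfd^p(x_1,y_1)\le\sum_{l=1}^k\sfd^p(x_l,y_l)\le\sum_{l=1}^k\sfd^p(x_{l+1},y_l)\le N(W+\eps)^p.
\]
We finish by taking the infimum over $\bar\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convergence}]
(1) The marginals of the plans $\lambda_n$ converge, so the sequence $(\lambda_n)$ is tight. Each of its cluster points belongs to $\Pi(\mu,\nu)$ and is ICM by Lemma \ref{lma:limit}. By Theorem \ref{thm:main} or Theorem \ref{thm:metric}, the only possible cluster point is $(\id,T)_\sharp\mu$.

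(2) Let $\eps>0$. Choose a compact set $E$ with $\mu(X\setminus E)<\eps$ on which $T$ is continuous. The set $\{(x,y):x\in E,\ \sfd(y,T(x))\ge\eps\}$ is closed, and it is null for $(\id,T)_\sharp\mu$. By (1) its $\lambda_p$-measure tends to zero. Since the first marginal of $\lambda_p$ is $\mu$, we get
\[
 \limsup_{p\to\infty}\lambda_p\big(\{(x,y):\sfd(y,T(x))\ge\eps\}\big)\le\eps.
\]
As $\supp\nu$ is bounded and $\eps$ is arbitrary, the first limit follows.

Finally, $\|\sfd\|_{L^\infty(\lambda_p)}\ge W_\infty(\mu,\nu)$ by definition. Since $\supp\nu$ is compact, Lemma \ref{lma:longest} gives
\[
 \limsup_{p\to\infty}\|\sfd\|_{L^\infty(\lambda_p)}\le W_\infty(\mu,\nu)+\eps\qquad\text{for every }\eps>0.\qedhere
\]
\end{proof}

In $\R^d$ we can take $\eps=1/p$ and $N\le Cp^d$ in Lemma \ref{lma:longest}. Thus for compactly supported measures the longest transport distance of $\lambda_p$ exceeds $W_\infty(\mu,\nu)$ by at most $O(p^{-1}\log p)$.

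\end{document}
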